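\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hl}{hull}
\DeclareMathOperator{\Out}{Out}
\newcommand{\baf}{\equiv^{\operatorname{bf}}}
\newcommand{\bb}{\mathbb}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}
\newcommand{\bV}{\mathbf V}
\newcommand{\Kbar}{\overline K}

\begin{document}

\title[Special linear groups over infinitely generated fields]{W$^*$-superrigidity of projective special linear groups over infinitely generated fields}
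\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $n\geq 3$ and $K$ is a field that is neither finitely generated nor algebraic over a finite field, then $\PSL_n(K)$ is W$^*$-superrigid: every isomorphism from $L(\PSL_n(K))$ onto the von Neumann algebra of a discrete group is induced, up to unitary conjugacy, by an isomorphism of groups. We extend the argument to twisted group von Neumann algebras and deduce, for countable such $K$, that $L(\SL_n(K))$ determines both $n$ and $K$. This proves a conjecture of Goldbring and Harrison-Trainor and shows that the back-and-forth equivalent von Neumann algebras that they built from nonisomorphic fields are nonisomorphic.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the gap between elementary equivalence and isomorphism for group von Neumann algebras. Goldbring and Harrison-Trainor \cite{GH} proved that if two groups are $\alpha$-back-and-forth equivalent for an infinite ordinal $\alpha$, then so are their von Neumann algebras, which are therefore elementarily equivalent. Their most natural examples are the groups $\SL_n(K)$ and $\SL_n(K')$, where $K$ and $K'$ are back-and-forth equivalent, nonisomorphic fields. Such fields are never finitely generated. In \cite[Section 4]{GH}, they conjectured that the following question has a positive answer:

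\begin{question}\label{mainquestion}
Let $n\geq 3$ and let $K$ and $K'$ be countable fields of characteristic $0$ that are not finitely generated. Does $L(\SL_n(K))\cong L(\SL_n(K'))$ imply $K\cong K'$?
\end{question}

We prove this conjecture. In fact, once the center is divided out, nothing at all needs to be assumed about the second group. Call a field \textbf{admissible} if it is neither finitely generated (as a field) nor algebraic over a finite field. All groups below are discrete, and $u_g$ and $v_h$ denote the canonical unitaries of $L(G)$ and $L(H)$.

\begin{thm}\label{main}
Let $K$ be an admissible field, let $n\geq 3$, and set $G=\PSL_n(K)$. If $H$ is any group and $\theta:L(G)\to L(H)$ is a $*$-isomorphism, then there are a group isomorphism $\beta:G\to H$ and a unitary $w\in L(H)$ such that $\theta(u_g)=wv_{\beta(g)}w^*$ for all $g\in G$.
\end{thm}

For example, $\PSL_3(\overline{\bb Q})$, $\PSL_3(\bb R)$, $\PSL_3(\bb C)$ and $\PSL_3(\bb F_p(t_1,t_2,\ldots))$ are W$^*$-superrigid. Infinite algebraic extensions of finite fields have to be excluded: for these, $G$ is locally finite and $L(G)$ is the hyperfinite II$_1$ factor. Our method does not cover finitely generated fields, such as $\bb Q$.

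The algebra $L(\SL_n(K))$ is a finite direct sum of twisted group von Neumann algebras of $\PSL_n(K)$. A twisted version of Theorem \ref{main} thus settles Question \ref{mainquestion}:

\begin{thm}\label{fields}
Let $K$ be a countable admissible field and let $n\geq 3$. If $K'$ is any field, $m\geq 2$, and $L(\SL_n(K))\cong L(\SL_m(K'))$, then $m=n$ and $K'\cong K$.
\end{thm}

The first W$^*$-superrigid groups were generalized wreath products, found by Ioana, Popa, and Vaes \cite{IPV}. The first examples with property (T) are due to Chifan, Ioana, Osin, and Sun \cite{CIOS}. Connes' conjecture that all ICC property (T) groups are W$^*$-superrigid has recently been refuted \cite{OAI1,Zhou}. The closest result to ours that we know of is in the recent preprint \cite{OAI2}, which establishes W$^*$-superrigidity, including twisted and stable versions, for ICC groups commensurable with property (T) lattices over local fields of characteristic $0$. Those groups are finitely generated. The groups in Theorem \ref{main} are simple, are not finitely generated, do not have property (T), and may have any characteristic. We do not use \cite{OAI2}.

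The proof rests on the following observation. Suppose that $C_1,C_2,C_3$ are distinct lines through the origin in a plane, viewed as abelian groups, and that $x\in L(C_1)$ and $y\in L(C_2)$ are unitaries with $xy\in L(C_3)$. The support of $xy$ is then a rectangle contained in a slanted line, so $x$ and $y$ are scalar multiples of group elements. The root subgroups of $G$ form many such triples of lines. A second group structure on $L(G)$ yields a comultiplication $\Delta$, and we show that $\Delta$ sends these triples, in a weak sense, into triples of the same kind. To do so, we attach to every subgroup $A\leq G$ an \emph{algebraic hull}. This is a projection-valued measure on the set of algebraic subgroups of $\PGL_n$, which records the smallest algebraic groups into whose von Neumann algebras $\Delta(L(A))$ intertwines. Infinite generation of $K$ is used once, to show that the hull of a root subgroup is a proper subgroup. The rest is projective geometry.

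Several ingredients are borrowed. The analytic framework is Popa's intertwining theory \cite{Popa}, including his method of controlling normalizers through intersections of conjugate subgroups. Algebraic hulls are modeled on Zimmer's hulls of cocycles \cite{Zimmer}, and their propagation along commuting subgroups is familiar from proofs of Margulis superrigidity, notably that of Bader and Furman \cite{BF}. The strategy of analyzing $\Delta$ so as to bound Fourier coefficients from below is that of \cite{IPV}, and the threefold comultiplication that accommodates cocycles comes from \cite{Ioana,DV}.

The paper is organized as follows. Section 2 constructs algebraic hulls. Section 3 collects what we need about the comultiplication. Section 4 proves Theorem \ref{main} and draws some consequences, among them a negative answer to \cite[Question 5.1]{GH}. Section 5 lists open questions. Section 6 treats twisted algebras and proves Theorem \ref{fields}.

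We take for granted the basic theory of tracial von Neumann algebras, of linear algebraic groups \cite{Borel}, and of property (T) \cite{BHV}. Model theory appears only in the applications.

\section{Hulls}

Throughout this section, $\Gamma$ is a countable group, $G$ is an arbitrary group, and $\pi:G\to \cU(L(\Gamma))$ is a homomorphism.

\subsection{Tight vectors}

The algebra $L(\Gamma)$ acts on $\ell^2(\Gamma)$ on the left, and we write $\xi c$ for the right action of $c\in L(\Gamma)$ on a vector $\xi$. Let $\rho(\gamma)\delta_s=\delta_{s\gamma^{-1}}$, and for $S\subseteq\Gamma$ let $P_S$ be the projection onto $\ell^2(S)$.

For a subgroup $C\leq\Gamma$, the algebra $\cN_C:=\rho(C)'$ is the basic construction for $L(C)\subseteq L(\Gamma)$. It carries the faithful normal semifinite trace
\[
\Tr_C(T)=\sum_{sC\in\Gamma/C}\langle T\delta_s,\delta_s\rangle,
\]
whose $2$-norm we denote by $\|\cdot\|_{2,C}$. It contains $L(\Gamma)$ and the projections $P_{sC}$, each of which has trace $1$. For $T\in\cN_C$ and $x\in L(\Gamma)$, we have
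\begin{equation}\label{bound}
\|Tx\delta_e\|\leq\|Tx\|_{2,C}\leq\|T\|_{2,C}\|x\|.
\end{equation}

We recall the usual averaging procedure. Let $\cU_0$ be a group of unitaries in $L(\Gamma)$ and let $T\in\cN_C$ be positive of finite trace. The orthogonal projection of $T$ onto the $\cU_0$-central vectors of $L^2(\cN_C)$ lies in the weakly closed convex hull of $\{u^*Tu:u\in\cU_0\}$. It is a positive operator of finite trace commuting with $\cU_0$, and we call it the \textbf{average} of $T$ over $\cU_0$.

\begin{defn}
Let $\Sigma\subseteq G$ and $C\leq \Gamma$. A vector $\xi\in\ell^2(\Gamma)$ is \textbf{$(\Sigma,C)$-tight} if for every $\epsilon>0$ there is a finite set $F\subseteq\Gamma$ such that
\[
\|(1-P_{FC})\pi(s)\xi\|<\epsilon\quad\text{for all }s\in\Sigma.
\]
For a subgroup $A\leq G$, we let $e(A,C)$ be the supremum of the projections of finite trace in $\pi(A)'\cap\cN_C$.
\end{defn}

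The $(\Sigma,C)$-tight vectors form a closed subspace. In the notation of \cite{Popa}, we have $e(A,C)\neq0$ if and only if $\pi(A)''\prec L(C)$. The advantage of keeping track of the projection itself is part (3) of the next lemma.

\begin{lem}\label{tight}
Let $A\leq G$ and $C,D\leq\Gamma$.
\begin{enumerate}
\item $e(A,C)$ is central in $\pi(A)'\cap\cN_C$.
\item The range of $e(A,C)$ is the space of $(A,C)$-tight vectors.
\item $e(A,C)e(A,D)=e(A,C\cap D)$.
\end{enumerate}
\end{lem}

\begin{proof}
The unitaries of $\pi(A)'\cap\cN_C$ permute its projections of finite trace, which gives (1).

Let $p$ be such a projection and let $\gamma\in\Gamma$. By \eqref{bound}, for all $a\in A$,\[
\|(1-P_{FC})\pi(a)p\delta_\gamma\|=\|(1-P_{FC})p\,\pi(a)\delta_\gamma\|\leq\|(1-P_{FC})p\|_{2,C},
\]
and the right-hand side tends to $0$ as $F$ increases. Hence the range of $e(A,C)$ consists of tight vectors. Next, we claim that
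\begin{equation}\label{mixing}
e(A,C)\xi=0\quad\Longrightarrow\quad\inf_{a\in A}\|P_{FC}\pi(a)\xi\|=0\ \text{ for all finite }F.
\end{equation}
Indeed, if the infimum is positive, then the average $T$ of $P_{FC}$ over $\pi(A)$ satisfies $\langle T\xi,\xi\rangle>0$, while $T$ is supported under $e(A,C)$. By \eqref{mixing}, a tight vector annihilated by $e(A,C)$ is zero. This proves (2).

By (2), $e(A,C\cap D)$ lies below both $e(A,C)$ and $e(A,D)$. To prove (3), it is thus enough to show that $\langle\xi,\eta\rangle=0$ whenever $\xi$ is an $(A,C)$-tight unit vector with $e(A,C\cap D)\xi=0$ and $\eta$ is an $(A,D)$-tight unit vector. Given $\epsilon$, choose $F$ witnessing tightness for both. Since $FC\cap FD\subseteq F'(C\cap D)$ for some finite set $F'$, we have
\[
|\langle\xi,\eta\rangle|=|\langle\pi(a)\xi,\pi(a)\eta\rangle|\leq2\epsilon+\|P_{F'(C\cap D)}\pi(a)\xi\|
\]
for all $a\in A$. Now apply \eqref{mixing}.
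\end{proof}

In particular, for fixed $A$, the projections $e(A,C)$ commute with one another. They increase with $C$, decrease with $A$, and do not change when $C$ is replaced by a subgroup of finite index. Moreover,
\[
\pi(g)e(A,C)\pi(g)^*=e(gAg^{-1},C),\quad \rho(\gamma)e(A,C)\rho(\gamma)^*=e(A,\gamma C\gamma^{-1}).
\]

\begin{lem}\label{product}
Let $\Sigma,\Sigma'\subseteq G$ and $C,D\leq\Gamma$. Let $E\in\cN_D$ be a projection whose range consists of $(\Sigma,C)$-tight vectors, and let $\xi$ be a $(\Sigma',D)$-tight vector such that $\pi(\Sigma')\xi$ is contained in the range of $E$. Then for every $\epsilon>0$ there are $k\in\bb N$ and a finite set $F\subseteq\Gamma$ such that every vector in $\pi(\Sigma\Sigma')\xi$ is within $\epsilon$ of a sum
\[
\sum_{j=1}^k\zeta_jc_j,\qquad \zeta_j\in\ell^2(FC),\quad\|\zeta_j\|\leq1,\quad c_j\in L(D),\quad\|c_j\|\leq k.
\]
In particular, if $C=D$, then $\xi$ is $(\Sigma\Sigma',C)$-tight.
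\end{lem}

\begin{proof}
Take $x\in L(\Gamma)$ with $\|x\delta_e-\xi\|<\epsilon/3$. Take a finite set $F'$ of representatives of distinct cosets of $D$ such that $\|(1-P_{F'D})\pi(s')\xi\|<\epsilon/3$ for all $s'\in\Sigma'$. Then $\pi(s')\xi$ is within $2\epsilon/3$ of
\[
P_{F'D}\pi(s')x\delta_e=\sum_{f\in F'}\delta_fc_f,
\]
where $c_f$ is the conditional expectation of $u_f^*\pi(s')x$ onto $L(D)$, so that $\|c_f\|\leq\|x\|$. Applying $\pi(s)E$ with $s\in\Sigma$, we see that $\pi(ss')\xi$ is within $2\epsilon/3$ of $\sum_f(\pi(s)E\delta_f)c_f$. The finitely many vectors $E\delta_f$ are $(\Sigma,C)$-tight. Thus, for a large $F$ independent of $s$ and $s'$, replacing each $\pi(s)E\delta_f$ by $P_{FC}\pi(s)E\delta_f$ changes the sum by less than $\epsilon/3$.
\end{proof}

We can now give a robust form of the observation from the introduction. Call a subset of $\ell^2(\Gamma)$ \textbf{sparse} if, for every $\epsilon>0$, it lies in the $\epsilon$-neighborhood of a bounded subset of $\ell^1(\Gamma)$.

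\begin{lem}\label{web}
Let $A_1,A_2,A_3\leq G$ satisfy $A_3\subseteq A_1A_2$. Let $C_1,C_2,C_3$ be subgroups of an abelian subgroup of $\Gamma$ with $C_1\cap C_3=C_2\cap C_3=\{e\}$. Suppose that $E\in\pi(A_2)'\cap\cN_{C_2}$ is a projection and that $E\leq e(A_j,C_j)$ for $j=1,2,3$. Then $\pi(A_3)\xi$ is sparse for every $\xi$ in the range of $E$.
\end{lem}

\begin{proof}
Apply Lemma \ref{product} with $(\Sigma,C)=(A_1,C_1)$ and $(\Sigma',D)=(A_2,C_2)$. As $\xi$ is also $(A_3,C_3)$-tight, there is a finite set $F'$ such that every vector in $\pi(A_3)\xi$ is within $2\epsilon$ of a vector $\sum_{j\leq k}P_{F'C_3}(\zeta_jc_j)$. After splitting into cosets, it suffices to show that
\[
\|P_{f'C_3}(\zeta c)\|_{\ell^1}\leq\|\zeta\|\,\|c\|_2\quad\text{for }\zeta\in\ell^2(fC_1)\text{ and }c\in L(C_2).
\]
The left-hand side is at most $\sum|\zeta(fs)|\,|c(t)|$, where the sum is over the pairs $(s,t)\in C_1\times C_2$ with $fst\in f'C_3$. Two such pairs satisfy $(s^{-1}s')(t^{-1}t')\in C_3$, so $s=s'$ if and only if $t=t'$. The Cauchy--Schwarz inequality finishes the proof.
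\end{proof}

\subsection{Observables}

\begin{defn}
Let $X$ be a countable set on which $\Gamma$ acts. An \textbf{observable} with values in $X$ is a family $Y=(Y_x)_{x\in X}$ of projections on $\ell^2(\Gamma)$ with sum $1$ such that $\rho(\gamma)Y_x\rho(\gamma)^*=Y_{\gamma x}$. For $A\leq G$, we say that $Y$ is \textbf{$A$-invariant} if every $Y_x$ commutes with $\pi(A)$.
\end{defn}

We treat commuting observables as random variables. Finitely many commuting observables form a single observable with projections $Y^1_{x_1}\cdots Y^k_{x_k}$, and an equivariant map can be applied to an observable by summing over fibers. If $\Phi$ is a $\Gamma$-invariant property of the values, we write $[\Phi]$ for the sum of the corresponding projections. It commutes with $\rho(\Gamma)$, so it belongs to $L(\Gamma)$ and has a trace $\tau([\Phi])$. When we assert that $\Phi$ holds, we mean that $[\Phi]=1$. Note that $[Y=Y']=1$ if and only if $Y$ and $Y'$ are the same family of projections.

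\begin{lem}\label{observable}
Let $Y$ be an $A$-invariant observable and let $\Gamma_x$ be the stabilizer of $x\in X$. Then $\Tr_{\Gamma_x}(Y_x)\leq1$, and so $Y_x\leq e(A,\Gamma_x)$. Moreover, $Y_x$ commutes with $e(A,C)$ for every $C\leq\Gamma$.
\end{lem}

\begin{proof}
We have $Y_x\in\cN_{\Gamma_x}$ and
\[
\Tr_{\Gamma_x}(Y_x)=\sum_{s\Gamma_x}\langle Y_x\delta_s,\delta_s\rangle=\sum_{s\Gamma_x}\langle Y_{sx}\delta_e,\delta_e\rangle\leq1.
\]
By Lemma \ref{tight}(3), it follows that $e(A,C)Y_x=e(A,C\cap\Gamma_x)Y_x$. The latter operator is self-adjoint by Lemma \ref{tight}(1), so $e(A,C)$ and $Y_x$ commute.
\end{proof}

\subsection{Algebraic hulls}

Let $\bG$ be a connected linear algebraic group over a countable algebraically closed field, identified with its group of points. It has countably many closed subgroups. Fix a homomorphism $\kappa:\Gamma\to\bG$, through which $\Gamma$ acts on them by conjugation. For a closed subgroup $\bL\leq\bG$, write $e(A,\bL):=e(A,\kappa^{-1}(\bL))$. This equals $e(A,\bL^\circ)$, where $\bL^\circ$ is the identity component.

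\begin{defn}
The \textbf{hull} of $A\leq G$ is the family of projections
\[
\hl(A)_{\bL}:=e(A,\bL)-\bigvee_{\bL'\subsetneq\bL}e(A,\bL'),
\]
where $\bL$ and $\bL'$ range over the closed connected subgroups of $\bG$.
\end{defn}

These projections are pairwise orthogonal by Lemma \ref{tight}(3), and induction on dimension gives $e(A,\bL)=\sum_{\bL'\subseteq\bL}\hl(A)_{\bL'}$. As $e(A,\bG)=1$, the hull is an observable. Conjugation by $\pi(g)$ takes $\hl(A)$ to $\hl(gAg^{-1})$, so $\hl(A)$ is invariant under the normalizer of $A$. By Lemma \ref{observable}, \emph{$\hl(A)$ commutes with every $A$-invariant observable}. These last two facts will justify all of our comparisons between hulls.

\begin{lem}\label{hull}
Let $S\leq G$ and let $\bN$ be an $S$-invariant observable whose values are closed subgroups of $\bG$.
\begin{enumerate}
\item If $A\leq S$, then $\hl(A)\subseteq\hl(S)$.
\item $\hl(S)$ normalizes $\bN$.
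\item If $S=A_1\cdots A_m$ for subgroups $A_j$ with $\hl(A_j)\subseteq\bN$, then $\hl(S)\subseteq\bN$.
\item If $S=A_1\cdots A_m$ is abelian, then each $\hl(A_j)$ is normal in $\hl(S)$, and $\hl(S)=\hl(A_1)\cdots\hl(A_m)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $\hl(S)_\bL\leq e(S,\bL)\leq e(A,\bL)$. Part (2) is the first assertion of Lemma \ref{observable}. For (3), fix $\bL$ and set $E=\bN_\bL$ and $C=\kappa^{-1}(\bL)$. Then $E\in\pi(S)'\cap\cN_C$ and $E\leq e(A_j,C)$ for all $j$. Repeated use of Lemma \ref{product} gives $E\leq e(S,C)$, as required. In (4), each $\hl(A_j)$ is $S$-invariant, hence normal in $\hl(S)$ by (1) and (2). Apply (3) to their product.
\end{proof}

\section{The comultiplication}\label{comult}

In this section, $G$ is a countably infinite simple group and $M=L(G)$. We suppose that $M$ is also generated by unitaries $(v_h)_{h\in H}$, indexed by a group $H$, such that $v_hv_k\in\bb Tv_{hk}$ and $\tau(v_h)=0$ for $h\neq e$. The scalars will only be needed in Section \ref{twisted}.

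Let $x\mapsto\bar x$ be the conjugate-linear $*$-automorphism of $M$ that fixes every $u_g$. Set $\Gamma=G\times G\times G$. The formula
\[
\Delta(v_h)=v_h\otimes\overline{v_h}\otimes v_h
\]
defines a trace-preserving embedding $\Delta:M\to L(\Gamma)$. We will apply the previous section to $\pi(g):=\Delta(u_g)$. The next two lemmas are versions of \cite[Proposition 7.2]{IPV}; we include proofs in order to cover the twisted case.

\begin{lem}\label{index}
Let $\Gamma_1,\Gamma_2$ be countable groups and let $\cU_0$ be a group of unitaries in $L(\Gamma_1\times\Gamma_2)$ of the form $w\otimes w'$, where the unitaries $w$ generate $L(\Gamma_1)$. If $C\leq\Gamma_1$ and $\cU_0''\prec L(C\times\Gamma_2)$, then $C$ has finite index in $\Gamma_1$.
\end{lem}

\begin{proof}
By Lemma \ref{tight}(2), there are a unit vector $\xi$ and a finite set $F\subseteq\Gamma_1$ such that $\langle(w^*P_{FC}w\otimes1)\xi,\xi\rangle\geq1/2$ for all $w\otimes w'\in\cU_0$. The average $T$ of $P_{FC}$ over the unitaries $w$ is therefore nonzero. It commutes with $L(\Gamma_1)$, so $\langle T\delta_s,\delta_s\rangle$ is a positive constant. Since $\Tr_C(T)<\infty$, the index is finite.
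\end{proof}

\begin{lem}\label{legs}
Let $\kappa:\Gamma\to G$ be one of the three coordinate projections and let $A,C\leq G$. Then $e(A,\kappa^{-1}(C))=0$ in each of the following cases:
\begin{enumerate}
\item $A$ is infinite and $C$ is trivial;
\item $A=G$ and $C\neq G$;
\item $A$ is nonamenable and $C$ is amenable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $a,g\in G$ and $\gamma\in\Gamma$, expanding $u_a$ in the basis $(v_h)$ gives
\[
\|P_{\kappa^{-1}(g)}\pi(a)\delta_\gamma\|^2=\sum_{h\in H}|\tau(u_av_h^*)|^2\,|\tau(v_hu_{\kappa(\gamma)g^{-1}})|^2.
\]
By dominated convergence, this tends to $0$ as $a\to\infty$. So there are no nonzero $(A,\ker\kappa)$-tight vectors.

(2) The algebra $\pi(G)''=\Delta(M)$ is generated by the elementary tensors $\Delta(v_h)$, and $G$ has no proper subgroups of finite index. Apply Lemma \ref{index}.

(3) Write $L(\Gamma)=B\mathbin{\bar\otimes}M$, where $M$ is the leg selected by $\kappa$. Since $C$ is amenable, the $L(\Gamma)$-bimodule $L^2(\cN_{\kappa^{-1}(C)})$ is weakly contained in
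\[
L^2(\cN_{\ker\kappa})=L^2(B)\otimes\big(L^2(M)\otimes L^2(M)\big).
\]
As $b$ runs through an orthonormal basis of $L^2(B)$ and $h,k$ run through $H$, the vectors $\Delta(v_h)(b\otimes1\otimes1)\Delta(v_k)$ form an orthonormal basis of this space. As a bimodule over $\Delta(M)$, it is thus a multiple of the coarse bimodule. Hence the representation of $G$ on $L^2(\cN_{\kappa^{-1}(C)})$ by conjugation is weakly contained in the regular representation, and a nonamenable subgroup has no nonzero fixed vectors.
\end{proof}

\begin{lem}\label{height}
If $\pi(G)\delta_e$ is sparse, then $\inf_{g\in G}\max_{h\in H}|\tau(u_gv_h^*)|>0$.
\end{lem}

\begin{proof}
There is $r$ such that every $\pi(g)\delta_e$ is within $1/2$ of a vector of $\ell^1$-norm at most $r$. So for each $g$ there is $\gamma=(\gamma_1,\gamma_2,\gamma_3)$ such that
\[
\frac1{2r}\leq|\langle\pi(g)\delta_e,\delta_\gamma\rangle|\leq\sum_h|\tau(u_gv_h^*)|\prod_{i=1}^3|\tau(v_hu_{\gamma_i}^*)|\leq\max_h|\tau(u_gv_h^*)|.\qedhere
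\]
\end{proof}

This is precisely the hypothesis of the following criterion.

\begin{fact}[Ioana, Popa, and Vaes {\cite[Theorem 3.1]{IPV}}]\label{IPV}
Let $G$ and $H$ be countable ICC groups with $L(G)=L(H)$. If $\inf_{g}\max_{h}|\tau(u_gv_h^*)|>0$, then there are an isomorphism $\beta:G\to H$, a character $\chi:G\to\bb T$, and a unitary $w$ such that $u_g=\chi(g)wv_{\beta(g)}w^*$ for all $g\in G$.
\end{fact}

\section{The main result}

Until the proof of Theorem \ref{main}, we fix a countable admissible field $K$ and $n\geq3$, and we work in the setting of Section \ref{comult} with $G=\PSL_n(K)$. This group is Zariski dense in the simple group $\bG=\PGL_n(\Kbar)$. Hulls are taken with respect to a fixed coordinate projection $\kappa:\Gamma\to G\subseteq\bG$. Lemmas \ref{legs} and \ref{observable} yield:
\begin{itemize}
\item[(H1)] The hull of an infinite subgroup is nontrivial.
\item[(H2)] A $G$-invariant observable with values in a $G$-set (on which $\Gamma$ acts through $\kappa$) takes only values that are fixed by $G$.
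\item[(H3)] The hull of a nonamenable subgroup is not solvable.
\end{itemize}

We use projective language, so that a \emph{point} is a one-dimensional subspace. For a point $p$ and a hyperplane $q$ of $K^n$, let $V_p\leq G$ be the group of transvections with center $p$, and $V_q\leq G$ the group of transvections with axis $q$. Each of these is a $K$-vector space of dimension $n-1$. Their one-dimensional subspaces are the \textbf{root subgroups} $V_p\cap V_q$, where $p\subseteq q$. We call their two-dimensional subspaces \textbf{pencils}. For a point or hyperplane $y$ of $\Kbar^n$, we define $\bV_y\leq\bG$ in the same way. The following facts are elementary:
\begin{itemize}
\item[(G1)] A pencil contains infinitely many root subgroups and is the product of any two of them. Its normalizer permutes them transitively.
\item[(G2)] Any two root subgroups are joined by a finite chain of root subgroups in which consecutive terms lie in a common pencil.
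\item[(G3)] $G=A_1\cdots A_m$ for some root subgroups $A_1,\ldots,A_m$ (Gaussian elimination).
\end{itemize}
For $2\leq k\leq n$, let $S_k\leq G$ be the image of the upper left copy of $\SL_k(K)$. When $k\geq3$, the root subgroups and pencils of $S_k$ are root subgroups and pencils of $G$, and (G1)--(G3) hold within $S_k$.

\subsection{Hulls of root subgroups are unipotent}

The next lemma is the only place where we use that $K$ is not finitely generated.

\begin{lem}\label{proper}
If $A$ is a root subgroup, then $\hl(A)\neq\bG$.
\end{lem}

\begin{proof}
Let $A$ be any infinite subgroup of a pencil $W$. By (H1) and Lemma \ref{hull}, $\hl(A)$ is a nontrivial normal subgroup of $\hl(W)$. Since $\bG$ is simple, $[\hl(A)=\bG]=[\hl(W)=\bG]$. By (G2), this projection $z\in L(\Gamma)$ depends neither on $A$ nor on $W$, and so it commutes with $\pi(G)$. We must show that $z=0$.

Let $K_0\subseteq K$ be an infinite, finitely generated subfield and set $C=G\cap\PGL_n(K_0)$. As $K_0\neq K$, we have $C\neq G$. We claim that
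\begin{equation}\label{malnormal}
C\cap g^{-1}Cg\text{ is not Zariski dense in }\bG\text{ for any }g\in G\setminus C.
\end{equation}
To see this, let $\bG$ act on $M_n(\Kbar)$ by conjugation, and let $\mathcal A$ be the linear span of $\bG$ in $\operatorname{End}(M_n(\Kbar))$. If $C\cap g^{-1}Cg$ is Zariski dense, then it contains a basis of $\mathcal A$. Conjugation by $g$ takes this $K_0$-rational basis to another one, so it preserves the set of $K_0$-rational elements of $\mathcal A$. Thus $g$ normalizes $\PGL_n(K_0)$. It then permutes the centers of the transvections in $\PGL_n(K_0)$, that is, the $K_0$-rational points of projective space. A projective transformation taking the standard frame to a $K_0$-rational frame is $K_0$-rational, so $g\in C$. This proves \eqref{malnormal}.

For $A$ as above and $gC\in G/C$, set
\[
Y(A)_{gC}:=z\,e(A,\kappa^{-1}(gCg^{-1})).
\]
Since $z=\hl(A)_\bG$, these are projections, and they are pairwise orthogonal by \eqref{malnormal} and Lemma \ref{tight}(3). We assign the complement of their sum to one additional, $G$-fixed value. This makes $Y(A)$ an observable, invariant under the normalizer of $A$. For $A\leq W$, we clearly have $Y(W)_{gC}\leq Y(A)_{gC}$. The reverse inequality follows from Lemma \ref{observable}, because $Y(A)$ is $W$-invariant. By (G2), $Y(A)$ does not depend on $A$, and so it is $G$-invariant. Now (H2) gives
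\begin{equation}\label{zero}
z\,e(A,D)=0,\quad\text{where }D=\kappa^{-1}(C).
\end{equation}

Since $K$ is not algebraic over a finite field, it has a subring $R$ isomorphic to $\bb Z$ or to $\bb F_p[t]$. The image $\Lambda\leq G$ of $\SL_3(R)$ has property (T). Take $A$ to be the intersection of $\Lambda$ with a standard root subgroup of $S_3$, and fix $\epsilon>0$. For $s\in\Lambda$, we have
\[
\|\pi(s)P_D\pi(s)^*-P_D\|_{2,D}^2=2-2\|P_D\pi(s)\delta_e\|^2,
\]
which tends to $0$ as $K_0$ increases to $K$. By property (T), when $K_0$ is large enough, the average $T$ of $P_D$ over $\pi(\Lambda)$ satisfies $\|T-P_D\|_{2,D}<\epsilon$. Then $\|T\delta_e-\delta_e\|<\epsilon$ by \eqref{bound}. But $T$ is supported under $e(A,D)$, so $zT=0$ by \eqref{zero}. Hence $\|z\|_2=\|z\delta_e\|<\epsilon$, and $z=0$.
\end{proof}

For a closed connected subgroup $\bL\leq\bG$, let $\mathcal C(\bL)$ be the set of closed connected normal subgroups of $\bL$ that contain the unipotent radical $R_u(\bL)$. The identity component of the normalizer $N_\bG(\bL)$ acts trivially on $\mathcal C(\bL)$. Indeed, a closed connected normal subgroup of the reductive group $\bL/R_u(\bL)$ is the product of a central torus and some simple factors, and a connected group can move neither.

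\begin{lem}\label{pigeon}
Let $W$ be a pencil. Suppose that either $S=W$, or $S=S_k$ with $k\geq3$ and $W$ is a pencil of $S_k$. For $A\leq S$, let $\bN(A)$ be the smallest member of $\mathcal C(\hl(S))$ containing $\hl(A)$. Then $\bN(A)=\bN(W)$ for every root subgroup $A\leq W$.
\end{lem}

\begin{proof}
The hulls of $S$ and of the subgroups of $W$ all commute. For distinct root subgroups $A,A'\leq W$, Lemma \ref{hull}(4) gives $\bN(A)\bN(A')=\bN(W)$. Thus $\bN(A)$ and $\bN(A')$ are never the same proper subgroup of $\bN(W)$.

Fix a $\Gamma$-orbit $\mathcal O$ of triples $(\bL,\bN,\bN')$ with $\bN,\bN'\in\mathcal C(\bL)$ and $\bN'\subsetneq\bN$, and set
\[
z_A=[(\hl(S),\bN(W),\bN(A))\in\mathcal O].
\]
Let $r$ be the number of components of $N_\bG(\bL)$, which depends only on $\mathcal O$. At most $r$ triples in $\mathcal O$ have a given first entry, so $\sum_Az_A\leq r$. On the other hand, by (G1), the infinitely many projections $z_A$ are conjugate under $\pi(G)$ and hence have the same trace. So they are all zero. Summing over $\mathcal O$ proves the lemma.
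\end{proof}

\begin{lem}\label{unipotent}
If $y$ is a point or a hyperplane of $K^n$ and $V$ is a subspace of $V_y$, then $\hl(V)$ is unipotent.
\end{lem}

\begin{proof}
For a closed connected subgroup $\bL$, let $\bL^t$ be the subgroup generated by all tori of $\bL$. It is closed and connected. Let $A$ be a root subgroup in a pencil $W$. By Lemma \ref{pigeon} with $S=W$, the quotient $\hl(W)/\hl(A)$ is unipotent, whence $\hl(A)^t=\hl(W)^t$. By (G2), this observable is $G$-invariant, so by (H2) its values are normal in $\bG$. They are proper by Lemma \ref{proper}, and thus trivial. This means that $\hl(A)$ is unipotent. By Lemma \ref{hull}(4), $\hl(V)$ is a product of normal unipotent subgroups, so it is unipotent as well.
\end{proof}

\subsection{Hulls of root subgroups are root subgroups}

For $\bL\leq\bG$, let $d(\bL)$ be the largest dimension of a composition factor of $\Kbar^n$ under the preimage of $\bL$ in $\operatorname{GL}_n(\Kbar)$. Connected unipotent subgroups of $\bG$ act on $\Kbar^n$ through their unique unipotent lifts.

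\begin{lem}\label{rank}
For $2\leq k\leq n$, we have $d(\hl(S_k))\geq k$.
\end{lem}

\begin{proof}
Each $S_k$ is nonamenable, as it contains the image of $\SL_2(\bb Z)$ or of $\SL_2(\bb F_p[t])$. So $d(\hl(S_k))\geq2$ by (H3). It remains to show that $d(\hl(S_{k-1}))<d(\hl(S_k))$ for $k\geq3$.

Apply Lemma \ref{pigeon} with $S=S_k$. By (G2), the observable $\bN(A)$ is the same for all root subgroups $A$ of $S_k$, so it is $S_k$-invariant. By (G3) and Lemma \ref{hull}(3), it equals $\hl(S_k)$. Let $V$ be the group of transvections in $S_k$ that fix the first $k-1$ basis vectors. It contains a root subgroup, so $\hl(S_k)$ is generated by its unipotent radical together with the conjugates of $\hl(V)$.

Let $Q$ be a composition factor for $\hl(S_k)$ of dimension at least $2$. The unipotent radical acts trivially on $Q$, so $\hl(V)$ does not. By Lemma \ref{unipotent}, the fixed space of $\hl(V)$ in $Q$ is therefore proper and nonzero. Since $S_{k-1}$ normalizes $V$, the hulls of $V$, $S_{k-1}$, and $S_k$ commute, and $\hl(S_{k-1})\subseteq\hl(S_k)$ normalizes $\hl(V)$. Hence $\hl(S_{k-1})$ acts reducibly on every such $Q$, as required.
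\end{proof}

\begin{lem}\label{roots}
If $A$ is a root subgroup of $G$, then $\hl(A)$ is a root subgroup of $\bG$. If $W$ is a pencil, then $\hl(W)$ is abelian, and $\hl(A)\cap\hl(A')$ is trivial for any two distinct root subgroups $A,A'\leq W$.
\end{lem}

\begin{proof}
Let $y$ be a point or a hyperplane of $K^n$. The group $V_y$ is normalized by a conjugate of $S_{n-1}$. By Lemmas \ref{hull}(2) and \ref{rank},
\begin{equation}\label{large}
d\big(N_\bG(\hl(V_y))\big)\geq n-1.
\end{equation}
Consequently, a proper nonzero subspace preserved by this normalizer is a point or a hyperplane, and no such subspace strictly contains another one. Let $Y(y)$ be the fixed space of the nontrivial unipotent group $\hl(V_y)$. This is an observable whose values are points and hyperplanes of $\Kbar^n$. When $Y(y)$ is a point, the fixed space of $\hl(V_y)$ in $\Kbar^n/Y(y)$ is nonzero, and hence is the whole quotient by \eqref{large}. In both cases,
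\[
\hl(V_y)\subseteq\bV_{Y(y)}.
\]
In particular, hulls of pencils are abelian.

Now let $p\subseteq q$ be a point and a hyperplane of $K^n$. The groups $V_p$ and $V_q$ normalize each other, so their hulls commute. We claim that $Y(p)\neq Y(q)$. Fix a point or hyperplane $x$ of $\Kbar^n$. By Lemma \ref{observable}, the projections $\xi_y:=Y(y)_x$ belong to $L^2(\cN_{\Gamma_x})$. The group $G$ acts on this Hilbert space by conjugation through $\pi$, with $g\xi_y=\xi_{gy}$, and there are no nonzero invariant vectors by Lemma \ref{legs}(2). Since $G$ is $2$-transitive on points, $\langle\xi_{p'},\xi_{p''}\rangle$ has the same value $c$ for all pairs of distinct points. It follows that the mean of the $\xi_{p'}$ over a finite set of points converges, as the size of the set tends to infinity, to a vector of squared norm $c$ that does not depend on the sets chosen. This vector is invariant, so $c=0$. Thus the vectors $\xi_{p'}$ are pairwise orthogonal. On the other hand, $\langle\xi_{p'},\xi_q\rangle$ is the same for all of the infinitely many points $p'\subseteq q$. By Bessel's inequality, it is $0$. So $Y(p)_xY(q)_x=0$ for all $x$, which is the claim.

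Set $A=V_p\cap V_q$. Then $\hl(A)$ is a nontrivial connected subgroup of $\bV_{Y(p)}\cap\bV_{Y(q)}$. For $x\neq x'$, the intersection $\bV_x\cap\bV_{x'}$ is either trivial or a root subgroup. As root subgroups are one-dimensional, $\hl(A)$ is a root subgroup.

Finally, let $A_1,A_2$ be distinct root subgroups of $V_y$ and extend them to a decomposition $V_y=A_1\oplus\cdots\oplus A_{n-1}$. By Lemma \ref{hull}(4), $\hl(V_y)$ is the linear subspace of $\bV_{Y(y)}$ spanned by the one-dimensional subspaces $\hl(A_j)$. Suppose that this subspace were proper. If $Y(y)$ is a point, then the fixed space of $\hl(V_y)$ would be larger than $Y(y)$, contrary to its definition. If $Y(y)$ is a hyperplane, then the centers of the transvections in $\hl(V_y)$ would span a proper nonzero subspace of $Y(y)$, contrary to \eqref{large}. So $\hl(V_y)$ has dimension $n-1$, and the subspaces $\hl(A_j)$ are independent.
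\end{proof}

\subsection{Superrigidity}

\begin{prop}\label{mainprop}
We have $\inf_{g\in G}\max_{h\in H}|\tau(u_gv_h^*)|>0$.
\end{prop}

\begin{proof}
Let $A_3$ be a root subgroup. Choose a pencil $W\supseteq A_3$ and two further root subgroups $A_1,A_2\leq W$. We now use all three coordinate projections, writing $\hl_i$ for the hull with respect to the $i$th one. The nine observables $\hl_i(A_j)$ are $W$-invariant, so they commute by Lemma \ref{observable}. Consider a nonzero product
\[
E=\prod_{i,j}\hl_i(A_j)_{\bL_{ij}}
\]
and set $C_j=\prod_{i=1}^3(G\cap\bL_{ij})\leq\Gamma$. Lemma \ref{tight}(3) gives $E\leq e(A_j,C_j)$. By Lemma \ref{roots}, for each $i$, the groups $\bL_{i1},\bL_{i2},\bL_{i3}$ lie in a common abelian group and have pairwise trivial intersections. The same then holds for $C_1,C_2,C_3$, and $E$ commutes with $\rho(C_2)$. By Lemma \ref{web}, $\pi(A_3)\xi$ is sparse for all $\xi$ in the range of $E$. The vectors $\xi$ for which $\pi(A_3)\xi$ is sparse form a closed subspace, and the projections $E$ sum to $1$. Hence $\pi(A_3)\delta_e$ is sparse.

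If $x,y\in L(\Gamma)$ are unitaries and $x',y'\in\ell^1(\Gamma)$, then
\[
\|xy-x'y'\|_2\leq\|x-x'\|_2+\|x'\|_{\ell^1}\|y-y'\|_2.
\]
Therefore, if $\pi(\Sigma)\delta_e$ and $\pi(\Sigma')\delta_e$ are sparse, then so is $\pi(\Sigma\Sigma')\delta_e$. By (G3), $\pi(G)\delta_e$ is sparse, and Lemma \ref{height} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Identify $L(G)$ with $L(H)$ by means of $\theta$. This algebra is a factor, so the two traces agree and $H$ is ICC. If $K$ is countable, then so is $H$, and the theorem follows from Proposition \ref{mainprop} and Fact \ref{IPV}, since $G$ has no nontrivial characters.

Suppose that $K$ is uncountable. Call $(G_0,H_0)$ a \emph{matched pair} if $G_0=\PSL_n(K_0)$ for a countable admissible subfield $K_0\subseteq K$, $H_0\leq H$, and $L(G_0)=L(H_0)$. Every element of $L(G)$ has countable support with respect to both bases. By closing off under supports in countably many steps, and adjoining a new transcendental element at each step, we see that any countable subsets of $G$ and $H$ are contained in a matched pair.

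Fix a matched pair $(G_0,H_0)$. By the countable case, after conjugating the $v_h$ by a unitary of $L(G_0)$, we may assume that $\{u_g:g\in G_0\}=\{v_h:h\in H_0\}$. It suffices to prove the same equality for every larger matched pair $(G_1,H_1)$. By the countable case again, some unitary $w\in L(G_1)$ conjugates $\{v_h:h\in H_1\}$ onto $\{u_g:g\in G_1\}$. In particular, $wu_gw^*=u_{\alpha(g)}$ for a homomorphism $\alpha:G_0\to G_1$. The Fourier coefficients of $w$ are then invariant under the action $s\mapsto\alpha(g)sg^{-1}$ of $G_0$ on $G_1$. So the support of $w$ is a union of finite orbits, which are fixed points because $G_0$ is infinite and simple. If $s$ and $s'$ are fixed points, then $s^{-1}s'$ centralizes $G_0$ and is thus trivial. Hence $w\in\bb Tu_s$ for some $s\in G_1$, and the desired equality follows.
\end{proof}

The last argument also shows that an automorphism of $G$ which becomes inner in $L(G)$ is inner in $G$. We therefore obtain:

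\begin{cor}
For $G$ as in Theorem \ref{main}, we have $\Out(L(G))\cong\Out(G)$.
\end{cor}

For instance, by the classical description of the automorphisms of $\PSL_n$ \cite[Chapter IV]{Dieudonne}, the outer automorphism group of $L(\PSL_3(\overline{\bb Q}))$ is $\operatorname{Gal}(\overline{\bb Q}/\bb Q)\times\bb Z/2\bb Z$.

We now return to model theory, writing $\baf_\alpha$ for the back-and-forth relations of \cite{GH}. Question 5.1 of that paper asks whether, for some $\alpha<\omega_1$, the relation $G\baf_\alpha H$ always implies $L(G)\cong L(H)$. The following corollary gives a negative answer by the route suggested there: it shows that the Scott ranks of countable W$^*$-superrigid groups are unbounded in $\omega_1$.

\begin{cor}\label{bf}
Let $\omega\leq\alpha<\omega_1$ and $n\geq3$. Let $K$ and $K'$ be nonisomorphic countable fields of characteristic $0$ with $K\baf_\alpha K'$. Then $\PSL_n(K)$ and $\PSL_n(K')$ are $\alpha$-back-and-forth equivalent, W$^*$-superrigid groups. Their von Neumann algebras are $\alpha$-back-and-forth equivalent and elementarily equivalent, but not isomorphic. For each $\alpha$, there are uncountably many such pairs $(K,K')$.
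\end{cor}

\begin{proof}
We first check that both fields are admissible. Suppose that a finite tuple $\vec a$ generates $K$, and choose $\vec b$ with $(K,\vec a)\baf_1(K',\vec b)$. Every element of $K'$ then has the same quantifier-free type over $\vec b$ as some element of $K$ has over $\vec a$, so it is a rational function of $\vec b$. This gives $K\cong K'$, a contradiction. The same applies to $K'$.

By \cite[Section 2.2]{GH}, uncountably many such pairs exist, and $\baf_\alpha$ passes to uniformly interpretable structures such as $\PSL_n$. The equivalences between the von Neumann algebras are the main results of \cite{GH}. The algebras are not isomorphic by Theorem \ref{main} and the following classical fact.
\end{proof}

\begin{fact}[Schreier and van der Waerden; see {\cite[Chapter IV]{Dieudonne}}]\label{SvdW}
If $K$ and $K'$ are infinite fields, $n\geq3$, $m\geq2$, and $\PSL_n(K)\cong\PSL_m(K')$, then $n=m$ and $K\cong K'$.
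\end{fact}

\section{Some open questions}

The most pressing question concerns the fields that we have left out.

\begin{question}
Is $\PSL_n(K)$ W$^*$-superrigid for every infinite, finitely generated field $K$ and every $n\geq3$?
\end{question}

It would suffice to prove Lemma \ref{proper} for such fields, as the rest of the argument applies to them unchanged. For $n=2$, there are no pencils and no infinite subgroups with property (T), so a different approach seems necessary:

\begin{question}
If $K$ is admissible, does $L(\PSL_2(K))$ determine $K$?
\end{question}

Corollary \ref{bf} shows that the theory of $L(\PSL_n(K))$ does not determine $K$. It might still determine the theory of $K$:

\begin{question}
Let $n\geq3$ and let $K$ and $K'$ be admissible fields. Does $L(\PSL_n(K))\equiv L(\PSL_n(K'))$ imply $K\equiv K'$?
\end{question}

\section{An extension to twisted group von Neumann algebras}\label{twisted}

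Given a $2$-cocycle $\mu:H\times H\to\bb T$, the \textbf{twisted group von Neumann algebra} $L_\mu(H)$ is the tracial von Neumann algebra generated by unitaries $(v_h)_{h\in H}$ with $v_hv_k=\mu(h,k)v_{hk}$ and $\tau(v_h)=0$ for $h\neq e$. Proposition \ref{mainprop} was proved in this generality. In place of Fact \ref{IPV}, we use the following:

\begin{fact}[Krogager and Vaes {\cite[Theorem 4.1]{KV}}]\label{KV}
Let $\Lambda$ be a countable ICC group and let $\mathcal G\leq\cU(L(\Lambda))$. Suppose that:
\begin{enumerate}
\item $\inf_{x\in\mathcal G}\max_{s\in\Lambda}|\tau(xu_s^*)|>0$;
\item $\mathcal G''\not\prec L(C_\Lambda(s))$ for all $s\neq e$, where $C_\Lambda(s)$ is the centralizer of $s$;
\item the conjugation representation of $\mathcal G$ on $\ell^2(\Lambda)\ominus\bb C\delta_e$ has no nonzero finite-dimensional subrepresentation.
\end{enumerate}
Then there is a unitary $w\in L(\Lambda)$ with $w\mathcal Gw^*\subseteq\bb T\{u_s:s\in\Lambda\}$.
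\end{fact}

\begin{thm}\label{twistedmain}
Let $K$ be a countable admissible field and let $n\geq3$. If $H$ is an ICC group and $L(\PSL_n(K))\cong L_\mu(H)$ for some $2$-cocycle $\mu$, then $H\cong\PSL_n(K)$.
\end{thm}

\begin{proof}
Set $G=\PSL_n(K)$ and $M=L(G)=L_\mu(H)$. Note that $H$ is countable. Let $\lambda_h$ denote the canonical unitaries of the untwisted algebra $L(H)$. Define an embedding $\sigma:M\to M\mathbin{\bar\otimes}L(H)=L(G\times H)$ by $\sigma(v_h)=v_h\otimes\lambda_h$. We verify the hypotheses of Fact \ref{KV} for $\Lambda=G\times H$ and $\mathcal G=\{\sigma(u_g):g\in G\}$.

The Fourier coefficient of $\sigma(u_g)$ at $(g,h)$ is $|\tau(u_gv_h^*)|^2$, so (1) follows from Proposition \ref{mainprop}.

The centralizer of a nontrivial element of $\Lambda$ is contained in a subgroup $C\times H$ or $G\times C$ with $C$ of infinite index. Since $\mathcal G''=\sigma(M)$ is generated by the tensors $v_h\otimes\lambda_h$, Lemma \ref{index} gives (2).

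For (3), note that $L^2(\sigma(M))\ominus\bb C1$ has no nonzero finite-dimensional invariant subspace, because $G$ is ICC. Suppose that $\mathcal V$ is a finite-dimensional invariant subspace orthogonal to $\sigma(M)$. The closure of $\mathcal V\sigma(M)$ is a $\sigma(M)$-bimodule of finite right dimension. Let $P$ be the projection onto it. The unitaries $1\otimes\lambda_k$ form an orthonormal basis of $\ell^2(\Lambda)$ as a right $\sigma(M)$-module, so the function
\[
k\mapsto\langle P(1\otimes\lambda_k),1\otimes\lambda_k\rangle
\]
is summable on $H$. It vanishes at $e$, and conjugating by $\sigma(v_h)$ shows that it is a class function. As $H$ is ICC, it is zero. Thus $\mathcal V=0$, proving (3).

We obtain a unitary $w$ and homomorphisms $\alpha:G\to G$ and $\beta:G\to H$ with $w\sigma(u_g)w^*\in\bb T(u_{\alpha(g)}\otimes\lambda_{\beta(g)})$. Set $C=\beta(G)$. Then $T=w^*P_{G\times C}w$ is a projection of trace $1$ in
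\[
\cN_{G\times C}\cong M\mathbin{\bar\otimes}(\ell^\infty(H/C)\rtimes H)
\]
that commutes with $\sigma(M)$. Write $T=\sum_{k,l\in H}v_k\otimes T_{k,l}\lambda_l$, where $T_{k,l}\in\ell^2(H/C)$ and $\sum\|T_{k,l}\|_2^2=1$. Since $T$ commutes with every $v_h\otimes\lambda_h$, the norm $\|T_{k,l}\|_2$ is invariant under simultaneous conjugation of $k$ and $l$. Hence $T=1\otimes T_{e,e}$, and $T_{e,e}$ is $H$-invariant. So $T=1$ and $[H:C]=\Tr_{G\times C}(1)=1$. Thus $\beta$ is onto, and it is injective because $G$ is simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
The algebra $L(\SL_m(K'))$ is infinite-dimensional with separable predual, so $K'$ is countably infinite. Hence $H=\PSL_m(K')$ is infinite and simple, and in particular ICC. Decomposing along the characters of the finite center of $\SL_m(K')$ expresses $L(\SL_m(K'))$ as a finite direct sum of factors of the form $L_\mu(H)$. In the same way, the trivial character exhibits the factor $L(\PSL_n(K))$ as a direct summand of $L(\SL_n(K))$. It follows that $L(\PSL_n(K))\cong L_\mu(H)$ for some $\mu$. By Theorem \ref{twistedmain}, $\PSL_n(K)\cong\PSL_m(K')$, and Fact \ref{SvdW} completes the proof.
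\end{proof}

In particular, for all pairs of fields as in Corollary \ref{bf} and all $n\geq3$, the elementarily equivalent algebras $L(\SL_n(K))$ and $L(\SL_n(K'))$ of \cite{GH} are not isomorphic.

\end{document}
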